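\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cond}{Condition}
\renewcommand{\thecond}{\Alph{cond}}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ql}{\overline{\QQ}_l}
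\newcommand{\Fpbar}{\overline{\FF}_p}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Xsf}{\mathsf{X}}
\newcommand{\Ksf}{\mathsf{K}}
\newcommand{\Usf}{\mathsf{U}}
\newcommand{\Zsf}{\mathsf{Z}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Mfr}{\mathfrak{M}}
\newcommand{\qfr}{\mathfrak{q}}
\newcommand{\Sscr}{\mathscr{S}}
\newcommand{\coh}[1]{\mathrm{H}^{#1}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\diag}{diag}
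\DeclareMathOperator{\cInd}{c-Ind}

\title[Coniveau and Newton strata]{The coniveau filtration on the special fibre of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Grothendieck's generalised Tate conjecture for the reduction of a projective Shimura variety of Hodge type at an odd hyperspecial prime $p$. We prove it, in every degree and every codimension, for the part of the cohomology on which the Satake parameter at $p$ satisfies a slope condition. The condition holds for ordinary parameters with maximal Galois group. Up to the middle degree the supports are unions of Newton strata. The proof rests on a description of the Frobenius eigenvalues on each cohomology group of a Newton stratum. As an application, we obtain the conjecture at almost all inert primes for the cohomology of unitary Shimura varieties attached to symmetric squares of suitable elliptic curves.
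\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Our purpose is to determine the coniveau filtration on the cohomology of the special fibre of a Hodge-type Shimura variety, under a condition on the Hecke eigenvalues at $p$. The problem is the following. Let $X$ be a smooth projective variety over $\FF_q$. If a class in $\coh i(X_{\Fpbar},\Ql)$ vanishes outside a closed subset of codimension $c$, then the Frobenius eigenvalues involved in it are divisible by $q^c$. The generalised Tate conjecture of Grothendieck \cite[\S10]{Gro} asserts the converse. For $i=2c$ it contains the usual Tate conjecture. Milne and Ramachandran \cite{MR} showed that its semisimple form follows from the Tate conjecture for the products of $X$ with abelian varieties, and a proof of the Tate conjecture for abelian varieties over finite fields has recently been announced \cite{OAI}. The motive of a Shimura variety is in general not known to be of abelian type, however, so here the supports have to be found by other means. On a moduli space the natural candidates are strata; \emph{cf.}\ \cite{Pay} for moduli of curves.

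For Shimura varieties, most of what is known concerns the case $i=2c$ and the basic Newton stratum. Tian and Xiao \cite{TX} constructed the generic Tate classes on the special fibres of quaternionic Shimura varieties. They also determined the contribution of Goren--Oort cycles of smaller codimension, and this is the closest precedent for our main theorem. Certain unitary cases were treated in \cite{HTX}. Xiao and Zhu \cite{XZ} described the classes of the components of the basic locus for Shimura varieties of Hodge type, and showed for certain unitary groups that these span the Tate classes with sufficiently general Satake parameter. Their method has been extended to ramified primes by van den Hove \cite{vdH}. We show that the remaining steps of the coniveau filtration come from the non-basic strata. We shall need no description of their irreducible components.

We work in the following setting. Let $(\Gsf,\Xsf)$ be a Shimura datum of Hodge type whose Shimura varieties are projective, of dimension $d$. Let $p$ be an odd prime, not dividing $|\pi_1(\Gsf^{\rm der})|$, such that $G\coloneqq\Gsf_{\QQ_p}$ is unramified. Let $\Ksf=\Ksf_p\Ksf^p$ be a sufficiently small level with $\Ksf_p$ hyperspecial. Fix a place of the reflex field above $p$, with residue field $\FF_q$, $q=p^f$, and let $S$ be the geometric special fibre of the integral canonical model. It is the union of Newton strata $S^b$, with dominant Newton points $\nu_b$.

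The spherical Hecke algebra $\Hcal$ of $(G(\QQ_p),\Ksf_p)$ acts on $\coh i(S)$, which is the sum of its generalised eigenspaces $\coh i(S)_\chi$. Let $\Lambda$ be the cocharacter group of a maximal split torus of $G$ and $W_0$ the relative Weyl group. The Satake parameters of $\chi$ form a $W_0$-orbit of homomorphisms $\theta\colon\Lambda\to\Qbar^\times$. We set
\[
 \wid_\theta(\lambda)\coloneqq\max_{v,v'}\big(v(\theta(\lambda))-v'(\theta(\lambda))\big),
\]
where $v,v'$ run through the valuations of $\Qbar$ with $v(p)=v'(p)=1$. This function extends to $\Lambda_\QQ$ by homogeneity. Let $\rho$ be half the sum of the positive absolute roots, and let $\defect(b)$ be the defect of $b$. We consider two conditions on $\chi$.

\begin{cond}[small slope]\label{condA}
For every non-empty Newton stratum $S^b$ and every Satake parameter $\theta$ of $\chi$, we have
\[
 \wid_\theta(\nu_b)>\langle2\rho,\nu_b\rangle-\defect(b)-2.
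\]
\end{cond}

\begin{cond}[totally ordinary]\label{condB}
For every Satake parameter $\theta$ of $\chi$ there is a valuation $v$ such that $v(\theta(\lambda))=\langle\rho,\lambda\rangle$ for all $\lambda\in\Lambda$.
\end{cond}

Condition~\ref{condB} implies Condition~\ref{condA}. It holds as soon as $\chi$ is ordinary at one $p$-adic place and its Satake parameters are conjugate under $\Gal(\Qbar/\QQ)$; \emph{cf.}\ Lemma~\ref{lem conditions}. Both conditions involve only the Hecke eigenvalues at $p$, and neither makes any assumption on Galois representations or on automorphic multiplicities.

The geometric input is the following description of the Frobenius eigenvalues on a single stratum.

\begin{introprop}[\emph{cf.}\ Prop.~\ref{prop stratum}]
Let $\alpha$ be an eigenvalue of the geometric Frobenius on $\coh j_c(S^b)_\chi$, for any $j$ and any character $\chi$ of $\Hcal$. Then there are a Satake parameter $\theta$ of $\chi$, a sign, and integers $n>0$ and $k$ such that
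\[
 \alpha^n=p^k\,\theta(nf\nu_b)^{\pm1}.
\]
\end{introprop}

It matters that this holds in each degree. Point counting on Newton strata, as in \cite{Kel}, sees only the alternating sum. We use the almost product structure of Newton strata, in the form of Mantovan's formula \cite{Man} as extended to Hodge type by Hamacher and Kim \cite{HK}. It reduces the proposition to a statement about Rapoport--Zink spaces. There we compare both Frobenius and the Hecke operators with one central element of the group $J_b(\QQ_p)$. The first comparison uses the reduction method of Deligne--Lusztig and He \cite{DL,He}, and the second uses the work of Fargues and Scholze \cite{FS}. The idea of combining \cite{FS} with Mantovan's formula in order to constrain Hecke eigenvalues is due to Koshikawa \cite{Kos}.

Let $Z_c\subset S$ be the union of the Newton strata of codimension at least $c$. Our main result is as follows.

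\begin{introthm}[\emph{cf.}\ Thm.~\ref{thm main}]
Assume that $\chi$ satisfies Condition~\ref{condA}. Then the generalised Tate conjecture holds for $\coh i(S)_\chi$, for every $i$. That is, a class in $\coh i(S)_\chi$ is supported in codimension $c$ if and only if it lies in the sum of the generalised eigenspaces of Frobenius for eigenvalues divisible by $q^c$. If $i\leq d$, every such class is supported on $Z_c$.
\end{introthm}

We do not prove the conjecture for the eigensystems which violate Condition~\ref{condA}. Nor do we know, for an arbitrary automorphic representation, how often that condition holds as $p$ varies; this is a form of the problem of ordinary primes. It can be verified in the following case, among others.

\begin{introthm}[\emph{cf.}\ Thm.~\ref{thm examples}]
Let $F$ be a totally real field of degree at least $3$, and let $\Ecal$ be a modular elliptic curve over $F$ without complex multiplication whose $j$-invariant generates $F$. Let $F'$ be a CM quadratic extension of $F$. Let $\Gsf$ be the similitude group of a three-dimensional hermitian space over $F'$ which is definite at some but not all real places. Then, for all but finitely many primes $p$ which are inert in $F'$, the generalised Tate conjecture holds for the part of $\coh*(S)$ attached to the symmetric square of $\Ecal$.
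\end{introthm}

The paper is organised as follows. The first two sections collect what we need about the coniveau filtration and about Mantovan's formula. In the third section we study the action of Frobenius on the cohomology of Rapoport--Zink spaces, and in the fourth that of the Hecke algebra. The main theorem is proved in the fifth section. In the sixth we verify Condition~\ref{condB} for two families of automorphic representations of unitary groups.

Throughout, $l\neq p$ is a prime, cohomology has coefficients in $\Ql$, and we fix embeddings of $\Qbar$ into $\CC$ and $\Ql$. A \emph{valuation} is always a valuation of $\Qbar$ with $v(p)=1$.

\section{Review of the coniveau filtration}

\subsection{The generalised Tate conjecture}
Let $X$ be the base change to $\Fpbar$ of a smooth projective $\FF_q$-scheme of pure dimension $d$. We write $\Fr$ for the geometric Frobenius. By \cite{Del}, its eigenvalues on $\coh i(X)$ are algebraic integers all of whose conjugates have absolute value $q^{i/2}$.

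\begin{defn}
A class in $\coh i(X)$ is \emph{supported} on a closed subset $Z$ if its restriction to $X\setminus Z$ vanishes. Let $N^c\coh i(X)$ be the space of classes supported on some closed subset of codimension at least $c$. Let $D^c\coh i(X)$ be the sum of the generalised eigenspaces of $\Fr$ for the eigenvalues $\alpha$ such that $\alpha/q^c$ is an algebraic integer.
\end{defn}

Both spaces are equal to $\coh i(X)$ if $c\leq0$. The next lemma is well known.

\begin{lem}\label{lem Gysin}
The space $N^c\coh i(X)$ is spanned by the images of the Gysin maps $\coh{i-2c'}(Y)(-c')\to\coh i(X)$ attached to morphisms $Y\to X$, where $Y$ is smooth and projective of dimension $d-c'$ with $c'\geq c$. In particular $N^c\coh i(X)\subset D^c\coh i(X)$.
\end{lem}
\begin{proof}
Given a closed subset $Z$, let $Y$ be a disjoint union of smooth projective alterations of its irreducible components \cite{dJ}. The kernel of $\coh j(Z)\to\coh j(Y)$ has weights less than $j$. So $\coh j(X)\to\coh j(Z)$ and $\coh j(X)\to\coh j(Y)$ have the same kernel. Poincar\'e duality gives the first assertion. The second follows since $Y\to X$ is defined over a finite field and the Frobenius eigenvalues of $Y$ are algebraic integers.
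\end{proof}

By the \emph{generalised Tate conjecture} for a $\Fr$-stable subspace $V\subset\coh i(X)$ we mean the equality $V\cap N^c=V\cap D^c$ for all $c$. No semisimplicity of $\Fr$ is assumed.

\subsection{The width of an algebraic number}
Let $\Omega\subset\Qbar^\times$ be the group of numbers having a positive power in $p^\ZZ$. For $x\in\Qbar^\times$ we define the \emph{width}
\[
 \wid(x)\coloneqq\max_{v,v'}\,(v(x)-v'(x)).
\]
Then $\wid(x^n)=|n|\wid(x)$ for $n\in\ZZ$, and $\wid(xy)=\wid(x)$ for $y\in\Omega$.

\begin{lem}\label{lem width}
Let $\alpha$ be an eigenvalue of $\Fr$ on $D^c\coh i(X)$. Then $\wid(\alpha)\leq f(i-2c)$.
\end{lem}
\begin{proof}
The number $\alpha/q^c$ and its complex conjugate $q^{i-c}/\alpha$ are algebraic integers. Hence $fc\leq v(\alpha)\leq f(i-c)$ for every $v$.
\end{proof}

\section{Newton strata and Mantovan's formula}

We keep the notation and the assumptions of the introduction.

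\subsection{Group theoretic background}
Fix a maximal split torus of $G$, its centraliser $T$, and a Borel subgroup containing $T$. The Satake isomorphism identifies $\Hcal=\Ql[\Ksf_p\backslash G(\QQ_p)/\Ksf_p]$ with $\Ql[\Lambda]^{W_0}$. Thus a character $\chi$ of $\Hcal$ corresponds to a $W_0$-orbit of homomorphisms $\theta\colon\Lambda\to\Ql^\times$, its \emph{Satake parameters}. For $h\in\Hcal$ put $h^t(g)=h(g^{-1})$ and $\chi^\vee(h)=\chi(h^t)$. The Satake parameters of $\chi^\vee$ are the $\theta^{-1}$.

If $\chi$ occurs in the cohomology of the Shimura variety, then $\theta$ takes algebraic values, since Betti cohomology has a Hecke-stable rational structure. For $\lambda\in\Lambda_\QQ$ we then put $\wid_\theta(\lambda)=\wid(\theta(n\lambda))/n$, where $n>0$ is such that $n\lambda\in\Lambda$. This number is unchanged if $\theta$ is replaced by $\theta^{-1}$ or $\lambda$ by $-\lambda$. For this reason the sign conventions for Hecke operators and Newton points will play no role.

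\begin{lem}\label{lem conditions}
\begin{enumerate}
\item If $\chi$ satisfies Condition~\ref{condB}, then $\wid_\theta(\nu)\geq\langle2\rho,\nu\rangle$ for every Satake parameter $\theta$ and every $\nu\in\Lambda_\QQ$. In particular $\chi$ satisfies Condition~\ref{condA}.
\item Suppose that $v\circ\theta=\langle\rho,-\rangle$ for one valuation $v$ and one Satake parameter $\theta$, and that every Satake parameter is of the form $\gamma\circ\theta$ with $\gamma\in\Gal(\Qbar/\QQ)$. Then $\chi$ satisfies Condition~\ref{condB}.
\end{enumerate}
\end{lem}
\begin{proof}
The longest element $w_0\in W_0$ sends $\rho$ to $-\rho$. Applying Condition~\ref{condB} to $\theta$ and to $\theta\circ w_0$, we get valuations with $v\circ\theta=\langle\rho,-\rangle$ and $v'\circ\theta=-\langle\rho,-\rangle$. This gives (1). For (2), use the valuation $v\circ\gamma^{-1}$ for the parameter $\gamma\circ\theta$.
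\end{proof}

\subsection{Stratification of the special fibre}
The integral canonical model $\Sscr$ of $\Sh_\Ksf(\Gsf,\Xsf)$ is smooth \cite{Kis10} and projective \cite{MP}. So $\coh i(S)$ is identified with the cohomology of the geometric generic fibre, and it carries an action of $\Hcal$ commuting with $\Fr$. The adjoint of $h\in\Hcal$ for the Poincar\'e pairing is $h^t$.

If $V$ is a finite-dimensional space with commuting actions of $\Hcal$ and $\Fr$, we write $V_{\chi,\alpha}$ for the simultaneous generalised eigenspace. We say that $(\chi,\alpha)$ \emph{occurs} in $V$ if it is non-zero. The functor $V\mapsto V_{\chi,\alpha}$ is exact.

Recall that $\defect(b)$ is the difference of the $\QQ_p$-ranks of $G$ and of the $\sigma$-centraliser $J_b$ of $b$. By \cite{RR}, the Newton point can only decrease under specialisation. By \cite{Ham}, the closure of a Newton stratum is a union of Newton strata, and every non-empty $S^b$ has pure codimension $c_b$ given by
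\begin{equation}\label{eq codim}
 d-2c_b=\langle2\rho,\nu_b\rangle-\defect(b).
\end{equation}
In particular $Z_c=\bigcup_{c_b\geq c}S^b$ is closed.

\subsection{Mantovan's formula}\label{ssect Mantovan}
The action of $\Hcal$ is compatible with the stratification in the following sense. In \cite[\S6.1]{HK} the Hecke correspondences at $p$ are extended to integral models with deeper level. Both projections are proper, and the two preimages of a Newton stratum coincide, because the two pull-backs of the universal abelian scheme are isogenous compatibly with the tensors. Hence $G(\QQ_p)$ acts on the limit, over the level at $p$, of the compactly supported cohomology of the nearby cycles over any locally closed union $U$ of Newton strata. As $\Sscr$ is smooth, the $\Ksf_p$-invariants are $\coh*_c(U)$. So $\Hcal$ acts on $\coh*_c(U)$. The action commutes with $\Fr$ and with the excision sequences for such unions, and for $U=S$ it is the one above.

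Fix a non-empty stratum $S^b$. We choose the representative $b\in G(\breve\QQ_p)$ to be \emph{decent}, as in \cite[\S4.1]{HK}. This means that
\begin{equation}\label{eq decent}
 (b\sigma)^r=z\,\sigma^r,\qquad z\coloneqq(r\nu)(p),
\end{equation}
for all sufficiently divisible $r$. Here $\nu$ is the slope cocharacter of $b$, which is conjugate to $\nu_b$. We always take $r$ divisible by $f$. The element $b$ and the group $J\coloneqq J_b(\QQ_p)$ are contained in $G(\QQ_{p^r})$, and $z$ is central in $J$; \emph{cf.}\ \cite[Ch.~1]{RZ}.

Let $\Mfr^b$ be the Rapoport--Zink space of level $\Ksf_p$, let $\Mcal^b$ be its geometric generic fibre, and let $\Ig^b$ be the perfect Igusa variety. The Weil descent datum of $\Mfr^b$ gives an action of the Weil group on cohomology. We again write $\Fr$ for a fixed lift of the geometric Frobenius. The algebra $\Hcal$ acts on $\RG_c(\Mcal^b)$ by Hecke correspondences. Let $D(J)$ be the derived category of smooth representations of $J$. For $V\in D^b(J)$ we set
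\[
 \mathrm E^j_b(V)\coloneqq\Hom_{D(J)}\big(\RG_c(\Mcal^b),V[j-2d]\big)(-d).
\]
This is a cohomological functor, on which $\Hcal$ and $\Fr$ act through the first argument and the Tate twist.

\begin{thm}[{\cite[\S\S1.4--1.5, \S6.2]{HK}}]\label{thm HK}
\begin{enumerate}
\item The complex $\RG_c(\Mcal^b)$ is bounded, and its cohomology is finitely generated over $J$.
\item For a smooth representation $V$ of $J$, there is a $\Fr$-equivariant isomorphism
\[
 \mathrm E^j_b(V)\cong\coh j\big(\RG_c(\Mfr^{b,\red})\otimes^{\mathrm L}_{C^\infty_c(J)}V\big).
\]
\item There is an isomorphism $\coh j_c(S^b)\cong\mathrm E^j_b(\RG_c(\Ig^b))$ which commutes with $\Hcal$ and $\Fr$.
\end{enumerate}
\end{thm}

Parts (1) and (2) rest on Mieda's duality theorem \cite{Mie}. In (2) we have used that the nearby cycles on $\Mfr^b$ are trivial at hyperspecial level. Part (3) is obtained from the $G(\QQ_p)$-equivariant formula of \cite[\S6.2]{HK} by taking $\Ksf_p$-invariants. The two axioms of \cite{HK} hold in our setting: the first by \cite[\S1.4]{Kis17}, and the second by properness.

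\section{Frobenius on the cohomology of Rapoport--Zink spaces}

In this section we show that, up to elements of $\Omega$, a power of Frobenius acts on the cohomology of $\Mfr^{b,\red}$ like the central element $z$.

\subsection{Schemes of supersingular type}
Let $Y$ be a separated scheme of finite dimension, locally perfectly of finite type over a finite field of characteristic $p$. We define $\coh*_c(Y_{\Fpbar})$ as the direct limit over the quasi-compact open subschemes.

\begin{defn}
We say that $Y$ is \emph{of supersingular type} if Frobenius on $\coh*_c(Y_{\Fpbar})$ is annihilated by a non-zero polynomial with all its roots in $\Omega$.
\end{defn}

This property is insensitive to finite extensions of the base field, because $x\in\Omega$ if and only if $x^n\in\Omega$. It passes from $Y$ to any disjoint union of copies of $Y$.

\begin{lem}\label{lem devissage}
\begin{enumerate}
\item Let $Y'\subset Y$ be closed. If two of $Y$, $Y'$ and $Y\setminus Y'$ are of supersingular type, then so is the third.
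\item Suppose that $Y$ is of supersingular type. Then so is the complement of finitely many disjoint sections in a perfected $\PP^1$-bundle over $Y$.
\item Let $\pi\colon\widetilde Y\to Y$ be an \'etale locally trivial bundle of perfected flag varieties, with a relatively ample line bundle. If $\widetilde Y$ is of supersingular type, then so is $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the excision sequence. The direct images of $\Ql$ under a $\PP^1$-bundle are $\Ql$ and $\Ql(-1)$, so (2) follows from the Leray spectral sequence and (1). In (3) the map $\pi^*$ is injective on $\coh*_c$. Indeed, multiplication by the top power of the ample class, followed by the trace map, is a left inverse up to a non-zero scalar.
\end{proof}

\subsection{Affine Deligne--Lusztig varieties}
Let $I\subset G(\breve\QQ_p)$ be a $\sigma$-stable Iwahori subgroup contained in the hyperspecial subgroup defined by $\Ksf_p$. Let $\Fl$ be the corresponding Witt vector affine flag variety \cite{Zhu,BS}, and let $\widetilde W$ be the Iwahori--Weyl group. Put $\phi=b\sigma$, and for $w\in\widetilde W$ let
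\[
 X_w(b)\coloneqq\{x\in\Fl\mid\inv(x,\phi x)=w\},
\]
where $\inv$ denotes the relative position. For sufficiently divisible $r$ this perfect scheme is stable under $\sigma^r$, so it is defined over $\FF_{p^r}$.

We use the reduction method of \cite[\S1]{DL} and \cite{He}; see \cite{HZZ} for its formulation in mixed characteristic. It rests on the following facts.
\begin{enumerate}
\item[(a)] If $s$ is a simple affine reflection and $\ell(sw\sigma(s))=\ell(w)$, then the perfect schemes $X_w(b)$ and $X_{sw\sigma(s)}(b)$ are isomorphic. The isomorphism is defined in terms of $\phi$ and relative positions, so it commutes with $\sigma^r$.
\item[(b)] By steps $w\mapsto sw\sigma(s)$ which do not increase the length, every element of $\widetilde W$ can be brought to the following form $uw_1$ \cite[\S2]{HN}. The element $w_1$ is $\sigma$-straight, and $u$ lies in a finite standard parabolic subgroup $W_P$. Moreover $w_1$ is minimal in $W_Pw_1$, and $\mathrm{Ad}(w_1)\circ\sigma$ permutes the simple reflections of $W_P$.
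\item[(c)] Let $uw_1$ be as in (b), let $P$ be the parahoric subgroup attached to $W_P$, and let $\dot w_1$ be a lift of $w_1$. Then $X_{uw_1}(b)$ is empty unless $b$ is $\sigma$-conjugate to $\dot w_1$. Furthermore, $X_{uw_1}(\dot w_1)$ is a disjoint union of $J_{\dot w_1}(\QQ_p)$-translates of a perfected classical Deligne--Lusztig variety in $P/I$ \cite[\S\S3--4]{He}.
\end{enumerate}

\begin{prop}\label{prop ADLV}
For every $w\in\widetilde W$, the scheme $X_w(b)$ is of supersingular type.
\end{prop}
\begin{proof}
Suppose first that $w=uw_1$ is as in (b) and that $X_w(b)$ is non-empty. Choose $\dot w_1$ in the group generated by $p^{X_*(T)}$ and the Tits group of a $\sigma$-stable pinning. Since the Tits group is finite, $\dot w_1$ is decent. Let $g^{-1}b\sigma(g)=\dot w_1$. Comparing the equations (\ref{eq decent}) for $b$ and for $\dot w_1$, we find $\sigma^r(g)=g$ for sufficiently divisible $r$. So $X_w(b)\cong X_w(\dot w_1)$ over $\FF_{p^r}$.

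The group $J_{\dot w_1}(\QQ_p)$ commutes with $\sigma^r$. Thus by (c), $X_w(b)$ is, over a finite field, a disjoint union of copies of one perfected Deligne--Lusztig variety. The Frobenius eigenvalues on the compactly supported cohomology of such a variety are roots of unity times half-integral powers of $p$; \emph{cf.}\ \cite[Ch.~11]{Lus}, \cite[III.2.3]{DM}. This settles the present case.

In general we argue by induction on $\ell(w)$. By (a), (b) and the case just treated, we may assume that $w'\coloneqq sw\sigma(s)$ has length $\ell(w)-2$ for some $s$. Then $sw=w'\sigma(s)$ has length $\ell(w)-1$. By an \emph{$s$-line} we mean a fibre of the projection from $\Fl$ to the partial flag variety of type $s$. For $x\in X_w(b)$ there is a unique $y\in\Fl$ with
\[
 \inv(x,y)=s,\qquad\inv(y,\phi x)=sw.
\]
As $\inv(\phi x,\phi y)=\sigma(s)$, the point $y$ lies in $X_{w'}(b)$ or in $X_{sw}(b)$. This divides $X_w(b)$ into a closed subscheme $Y_1$ and its open complement $Y_2$.

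Conversely, let $y\in X_{w'}(b)\cup X_{sw}(b)$. The $\sigma(s)$-line through $\phi y$ contains a unique point $y'$ with $\inv(y,y')=w'$, and all its other points are in relative position $sw$ to $y$. Hence the points $x\in X_w(b)$ above $y$ are the points of the $s$-line through $y$ other than $y$ and $\phi^{-1}y'$. These two points coincide if $y\in X_{w'}(b)$, and they are distinct if $y\in X_{sw}(b)$. As we work with perfect schemes, $y\mapsto\phi^{-1}y'$ is a morphism. So $Y_1$ is the complement of a section in a $\PP^1$-bundle over $X_{w'}(b)$, and $Y_2$ is the complement of two disjoint sections in a $\PP^1$-bundle over $X_{sw}(b)$. We conclude by the induction hypothesis and Lemma~\ref{lem devissage}.
\end{proof}

\subsection{The Weil descent datum}

\begin{prop}\label{prop Frobenius}
Let $\tau$ be an irreducible smooth representation of $J$ with central character $\omega_\tau$, and let $\alpha$ be an eigenvalue of $\Fr$ on $\mathrm E^j_b(\tau)$. Then $\alpha^{r/f}\in\Omega\cdot\omega_\tau(z)^{\pm1}$.
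\end{prop}
\begin{proof}
The perfection of $\Mfr^{b,\red}$ is an affine Deligne--Lusztig variety in the affine Grassmannian \cite[\S4.3]{HK}, and $\sigma^r$ defines a model of it over $\FF_{p^r}$. Its preimage in $\Fl$ is a bundle of flag varieties, stratified by finitely many $X_w(b)$. By Proposition~\ref{prop ADLV} and Lemma~\ref{lem devissage}, this model is of supersingular type. Let $\Phi$ be its geometric Frobenius. It commutes with $J$, since $J\subset G(\QQ_{p^r})$.

The Weil descent datum is given by composing a quasi-isogeny with the $q$-Frobenius isogeny. On the affine Deligne--Lusztig variety it is therefore induced by $(b\sigma)^f$; \emph{cf.}\ \cite[3.48]{RZ}, \cite[\S4.4]{HK}. By (\ref{eq decent}) we get $\Fr^{r/f}=z^{\pm1}\Phi$ on $\coh*_c(\Mfr^{b,\red})$.

On $\Tor^{C^\infty_c(J)}_m(\coh n_c(\Mfr^{b,\red}),\tau)$, the action of the central element $z$ through the first variable is the scalar $\omega_\tau(z)^{\pm1}$. So $\Fr^{r/f}$ is annihilated there by a polynomial with roots in $\Omega\cdot\omega_\tau(z)^{\pm1}$. By Theorem~\ref{thm HK}(2), the space $\mathrm E^j_b(\tau)$ has a finite $\Fr$-stable filtration by subquotients of these groups, and the assertion follows.
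\end{proof}

\section{Hecke operators on the cohomology of Rapoport--Zink spaces}

We now relate $\omega_\tau(z)$ to the Satake parameter. Frobenius plays no part in this section.

\subsection{Review of the spectral Bernstein centre}
The tower over $\Mcal^b$ is a local Shimura variety, compatibly with the action of $G(\QQ_p)\times J$; \emph{cf.}\ \cite{Shen}, \cite[\S4.10]{PR}. Let $\Zcal$ be the ring of $\widehat G$-invariant functions on the scheme of $L$-parameters of $G$ over $\Ql$. Its elements separate the conjugacy classes of semisimple parameters \cite[\S VIII.3]{FS}. For an irreducible smooth representation $\pi$ of a $p$-adic reductive group, let $\varphi_\pi$ be its Fargues--Scholze parameter. We use the following results of \cite{FS}.
\begin{enumerate}
\item[(a)] Up to shift and Tate twist, $\RG_c(\Mcal^b)$ is obtained from $\cInd_{\Ksf_p}^{G(\QQ_p)}\mathbf 1$ by extending by zero to $\Bun_G$, applying a Hecke functor, and restricting to the stratum of $b$. The algebra $\Hcal$ acts by endomorphisms of $\cInd_{\Ksf_p}^{G(\QQ_p)}\mathbf 1$ \cite[\S IX.3]{FS}.
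\item[(b)] The ring $\Zcal$ acts on the identity functor of $D_{\rm lis}(\Bun_G,\Ql)$, and this action commutes with the Hecke functors \cite[\S IX.5]{FS}.
\item[(c)] Let $M\subset G$ be the centraliser of $\nu_b$, of which $J_b$ is an inner form. For the induced action on $D(J)$, an element $\zeta\in\Zcal$ acts on an irreducible $\tau$ by $\zeta(\varphi'_\tau)$. Here $\varphi'_\tau$ is obtained by twisting $\varphi_\tau$ by the unramified character sending Frobenius to $(2\rho-2\rho_M)(p^{\pm1/2})$, and composing with ${}^LM\hookrightarrow{}^LG$ \cite[Thm.~IX.7.2]{FS}. On the stratum of the trivial bundle, $\zeta$ acts on an irreducible $\pi$ by $\zeta(\varphi_\pi)$.
\item[(d)] The map $\pi\mapsto\varphi_\pi$ is compatible with class field theory, central characters and parabolic induction \cite[Thm.~I.9.6]{FS}. In particular it gives the usual parameter of an unramified representation.
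\end{enumerate}

\subsection{Central characters and Satake parameters}

\begin{prop}\label{prop Hecke}
Let $\tau$ be an irreducible smooth representation of $J$, and suppose that $\mathrm E^j_b(\tau)$ contains an eigenvector for $\Hcal$ with character $\chi$. Then $\omega_\tau(z)\in\Omega\cdot\theta(r\nu_b)^{\pm1}$ for some Satake parameter $\theta$ of $\chi$.
\end{prop}
\begin{proof}
An element $\zeta\in\Zcal$ acts on $\cInd_{\Ksf_p}^{G(\QQ_p)}\mathbf1$ through some $h_\zeta\in\Hcal$. By (a) and (b), it acts on $\RG_c(\Mcal^b)\in D(J)$ through $h_\zeta$ as well. Since $\zeta$ is an endomorphism of the identity functor of $D(J)$, its actions on $\mathrm E^j_b(\tau)$ through the two arguments of $\Hom$ agree. So $\chi(h_\zeta)=\zeta(\varphi'_\tau)$ by (c).

We also have $\chi(h_\zeta)=\zeta(\varphi_\pi)$, where $\pi$ is the irreducible quotient of $\cInd_{\Ksf_p}^{G(\QQ_p)}\mathbf1$ determined by $\chi$. As $\zeta$ is arbitrary, $\varphi'_\tau$ is $\widehat G$-conjugate to the unramified parameter $\varphi_\pi$.

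Let $m\rtimes\sigma\in{}^LM$ be the value of $\varphi'_\tau$ on Frobenius. It is semisimple, so after conjugation by $\widehat M$ we may assume $m\in\widehat T$. The semisimple $\widehat G$-classes in $\widehat G\rtimes\sigma$ are classified by the $W_0$-orbits in $\Hom(\Lambda,\Ql^\times)$; for both facts see \cite[\S6]{Bor}. Hence the homomorphism $\lambda\mapsto\lambda(m)$ on $\Lambda\subset X^*(\widehat T)$ equals $\theta^{\pm1}$ for some Satake parameter $\theta$ of $\chi$.

Finally, the central cocharacter $r\nu$ of $J_b$ corresponds to the central cocharacter $r\nu_b$ of $M$. It is dual to a character of ${}^LM$ which restricts to $r\nu_b$ on $\widehat T$. By (d), the value of this character on the image of Frobenius under $\varphi_\tau$ is $\omega_\tau(z)^{\pm1}$. The twist in (c) changes this value by an element of $\Omega$. So $\omega_\tau(z)\in\Omega\cdot(r\nu_b)(m)^{\pm1}$, as required.
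\end{proof}

\section{The coniveau filtration on the special fibre}

\subsection{Frobenius eigenvalues on Newton strata}

\begin{prop}\label{prop stratum}
Suppose that $(\chi,\alpha)$ occurs in $\coh j_c(S^b)$. Then
\[
 \alpha^{r/f}\in\Omega\cdot\theta(r\nu_b)^{\pm1}
\]
for some Satake parameter $\theta$ of $\chi$. If $\theta$ takes algebraic values, it follows that $\wid(\alpha)=f\cdot\wid_\theta(\nu_b)$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm HK}(3) and the long exact sequences for truncations, $(\chi,\alpha)$ occurs in $\mathrm E^*_b(V)$ with $V=\coh k_c(\Ig^b)$ for some $k$. The representation $V$ is admissible, because its invariants under small open subgroups are the cohomology groups of finite covers of a central leaf. All the spaces involved are therefore finite-dimensional, by Theorem~\ref{thm HK}(1).

Again by Theorem~\ref{thm HK}(1), the complex $\RG_c(\Mcal^b)$ lies in finitely many Bernstein blocks. We may replace $V$ by its summand in these blocks, which has finite length. By the long exact sequences once more, $(\chi,\alpha)$ occurs in $\mathrm E^*_b(\tau)$ for an irreducible subquotient $\tau$ of $V$. Now combine Propositions~\ref{prop Frobenius} and~\ref{prop Hecke}.
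\end{proof}

\begin{cor}\label{cor support}
Suppose that $(\chi,\alpha)$ occurs in $\coh i(S)$. Let $Z\subset S$ be a closed union of Newton strata. Assume that $\wid(\alpha)\neq f\cdot\wid_\theta(\nu_b)$ for every stratum $S^b\not\subset Z$ and every Satake parameter $\theta$ of $\chi$. Then $\coh i(S)_{\chi,\alpha}$ is supported on $Z$.
\end{cor}
\begin{proof}
Put $U=S\setminus Z$ and $\alpha^\vee=q^d/\alpha$. We have $\wid(\alpha^\vee)=\wid(\alpha)$ and $\wid_{\theta^{-1}}=\wid_\theta$. So by Proposition~\ref{prop stratum} the pair $(\chi^\vee,\alpha^\vee)$ does not occur in $\coh*_c(S^b)$ for any $S^b\subset U$. By excision it does not occur in $\coh{2d-i}_c(U)$.

Under the Poincar\'e pairing, $\coh i(S)_{\chi,\alpha}$ is orthogonal to every generalised eigenspace of $\coh{2d-i}(S)$ other than that of $(\chi^\vee,\alpha^\vee)$. It is therefore orthogonal to the image of $\coh{2d-i}_c(U)$. By Poincar\'e duality on $U$, it restricts to zero in $\coh i(U)$.
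\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm main}
Let $\chi$ occur in $\coh*(S)$ and satisfy Condition~\ref{condA}. Then for all $i$ and $c$ we have
\[
 \coh i(S)_\chi\cap N^c=\coh i(S)_\chi\cap D^c.
\]
If $i\leq d$, this space is supported on $Z_c$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem Gysin} we only need to show that $\coh i(S)_{\chi,\alpha}\subset N^c$ whenever $\alpha$ is divisible by $q^c$.

Let $i\leq d$, and assume that $\coh i(S)_{\chi,\alpha}\neq0$. If $S^b\not\subset Z_c$, then $c_b\leq c-1$. By Condition~\ref{condA}, the formula (\ref{eq codim}) and Lemma~\ref{lem width}, every Satake parameter $\theta$ of $\chi$ satisfies
\[
 f\cdot\wid_\theta(\nu_b)>f(d-2c_b-2)\geq f(d-2c)\geq f(i-2c)\geq\wid(\alpha).
\]
By Corollary~\ref{cor support}, the space $\coh i(S)_{\chi,\alpha}$ is supported on $Z_c$.

Now let $i=d+k$ with $k>0$. Let $\eta$ be the first Chern class of the Hodge line bundle, which is ample on $S$. Multiplication by $\eta$ commutes with $\Hcal$, since on the generic fibre the two pull-backs of this line bundle to a Hecke correspondence are isomorphic. By the hard Lefschetz theorem \cite{Del},
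\[
 \coh{d+k}(S)_{\chi,\alpha}=\eta^k\cdot\coh{d-k}(S)_{\chi,\alpha/q^k}.
\]
By the first case, $\coh{d-k}(S)_{\chi,\alpha/q^k}$ is supported on $Z_{c-k}$. A non-zero multiple of $\eta^k$ is the class of a complete intersection $Y$ of codimension $k$ which meets every component of $Z_{c-k}$ properly. Then the product is supported on $Y\cap Z_{c-k}$, which has codimension at least $c$.
\end{proof}

\subsection{Consequences}
Under Condition~\ref{condB} the support can be read off from the width.

\begin{cor}\label{cor ordinary}
Let $\chi$ satisfy Condition~\ref{condB}, suppose that $(\chi,\alpha)$ occurs in $\coh i(S)$, and put $e=\wid(\alpha)/f$. Then $i=d$, and $\coh d(S)_{\chi,\alpha}$ is supported on the union of the strata $S^b$ with $\langle2\rho,\nu_b\rangle\leq e$. This union has codimension $(d-e)/2$, and no non-zero class of $\coh d(S)_{\chi,\alpha}$ is supported in larger codimension.
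\end{cor}
\begin{proof}
The union $Z$ in question is closed, as Newton points decrease under specialisation. By Lemma~\ref{lem conditions}(1) and Corollary~\ref{cor support}, it supports $\coh i(S)_{\chi,\alpha}$. Its codimension is at least $(d-e)/2$ by (\ref{eq codim}). On the other hand, if a non-zero class of $\coh i(S)_{\chi,\alpha}$ lies in $N^c$, then $c\leq(i-e)/2$ by Lemmas~\ref{lem Gysin} and~\ref{lem width}. Hence $i\geq d$. So $\chi$ does not occur below the middle degree, and by hard Lefschetz it does not occur above it. For $i=d$ the two bounds coincide.
\end{proof}

We also obtain cases of the usual Tate conjecture for products.

\begin{cor}
Let $\chi$ satisfy Condition~\ref{condA}, and let $X$ be any smooth projective variety over $\Fpbar$. Then every Tate class in $\coh{2c+1}(S)_\chi\otimes\coh1(X)(c+1)$ is a $\Ql$-linear combination of classes of algebraic cycles on $S\times X$.
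\end{cor}
\begin{proof}
Enlarge $\FF_q$ so that $X$ is defined over it and the class is fixed by Frobenius. If $\alpha\beta=q^{c+1}$ with $\beta$ an eigenvalue on $\coh1(X)$, then $\alpha=q^c\bar\beta$ is divisible by $q^c$. By Theorem~\ref{thm main} and Lemma~\ref{lem Gysin}, the class thus lies in the image of $\coh1(Y)\otimes\coh1(X)(1)$ for some smooth projective $Y\to S$ of pure dimension $d-c$. Frobenius acts semisimply on this space, so the class lifts to a Tate class. By Tate's theorem \cite{Tat}, the lift is a linear combination of divisor classes on $Y\times X$.
\end{proof}

\section{Unitary Shimura varieties in three variables}

We finish by verifying Condition~\ref{condB} in two families of examples, in which $W_0$ has order $2$ and $6$ respectively.

\subsection{Descent of automorphic representations}
Let $F$ be a totally real field of degree $g$, and let $F'$ be a CM quadratic extension. We fix a three-dimensional hermitian space over $F'$ which is indefinite at $m$ real places, where $0<m<g$. Let $\Usf$ be its unitary group and $\Gsf$ its group of similitudes with rational multiplier, both viewed over $\QQ$. The associated Shimura varieties are of PEL type, projective and of dimension $d=2m$. The group $\Gsf^{\rm der}$ is simply connected.

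\begin{lem}\label{lem descent}
Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_3(\Ad_{F'})$ whose central character is trivial on $\Ad_F^\times$. Assume that its parameter at every infinite place is $x\mapsto\diag(x/\bar x,1,\bar x/x)$. Then there is an automorphic representation $\pi$ of $\Gsf(\Ad)$ with the following properties. It has central character of finite order, it contributes to $\coh d(\Sh_\Ksf(\Gsf,\Xsf)(\CC),\CC)$ for small $\Ksf$, and its restriction to $\Usf$ has base change $\Pi$ at almost all places.
\end{lem}
\begin{proof}
By \cite[Thm.~13.3.3, \S14.6]{Rog}, $\Pi$ is the base change of an automorphic representation $\pi_\Usf$ of $\Usf(\Ad)$ whose archimedean component is a discrete series with trivial infinitesimal character.

Let $\Zsf$ be the centre of $\Gsf$ and $\Zsf^1=\Zsf\cap\Usf$. If $x\in\Gsf$ has multiplier $a$, then so does the scalar $\det(x)/a$. Hence $\Gsf(R)=\Zsf(R)\Usf(R)$ for every $\QQ$-algebra $R$. The central character of $\pi_\Usf$ is trivial at infinity, so it is a character of $\Zsf^1(\Ad_f)/\Zsf^1(\QQ)$. This is a closed subgroup of the profinite group $\Zsf(\Ad_f)/\Zsf(\QQ)$. Extending the character to the latter group, we obtain an extension of $\pi_\Usf$ to an automorphic representation $\pi$ of $\Gsf(\Ad)$ which is trivial on $\Zsf(\RR)$. It contributes to the cohomology by Matsushima's formula.
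\end{proof}

Fix such a $\pi$ and such a level $\Ksf$. For almost all $p$ the assumptions of the introduction are satisfied, and $\pi_p$ defines a character $\chi_{\pi,p}$ of $\Hcal$ occurring in $\coh d(S)$. Its Satake parameters send central cocharacters to roots of unity. So it suffices to check Condition~\ref{condB} on the cocharacters of the derived group.

\subsection{Verification of Condition~\ref{condB}}
We consider two choices of $\Pi$.

\smallskip\noindent\emph{Symmetric squares.}
Let $g\geq3$. Let $\Ecal$ be a modular elliptic curve over $F$, without complex multiplication over $\Qbar$, such that $\QQ(j(\Ecal))=F$. Let $\Pi$ be the base change to $F'$ of the adjoint lift \cite{GJ} of the automorphic representation attached to $\Ecal$. It is cuspidal, self-dual and invariant under $\Gal(F'/F)$, and has trivial central character.

\smallskip\noindent\emph{Cubic inductions.}
Let $F'=FF_0$ with $F_0$ imaginary quadratic. Let $L^+\not\subset F$ be a cyclic cubic extension of $\QQ$, and put $L=L^+F_0$. Let $\iota_1,\iota_2,\iota_3$ be the complex embeddings of $L$ extending a fixed embedding of $F_0$, and put $(n_1,n_2,n_3)=(1,0,-1)$. Let $\psi$ be a unitary Hecke character of $L$, trivial on $\Ad_{L^+}^\times$, with archimedean component
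\[
 x\mapsto\prod_{k=1}^3\big(\iota_k(x)/\overline{\iota_k(x)}\big)^{n_k}.
\]
Such characters are obtained by composing $x\mapsto x/\bar x$ with automorphic characters of the norm one torus of $L/L^+$. Let $\Pi$ be the automorphic induction \cite{AC} of $\psi\circ N_{LF/L}$ from $LF$ to $F'$. It is cuspidal since the $n_k$ are distinct.

\smallskip
In both cases $\Pi$ satisfies the assumptions of Lemma~\ref{lem descent}.

\begin{thm}\label{thm examples}
The character $\chi_{\pi,p}$ satisfies Condition~\ref{condB}
\begin{enumerate}
\item in the case of a symmetric square, for all but finitely many $p$ which are inert in $F'$;
\item in the case of a cubic induction, for all but finitely many $p$ which are inert in $F$ and split completely in $L$.
\end{enumerate}
For these primes the generalised Tate conjecture holds for $\coh*(S)_{\chi_{\pi,p}}$, and in particular for the $\pi_f$-isotypic part of $\coh*(S)$.
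\end{thm}
\begin{proof}
(1) Apart from finitely many $p$, the curve $\Ecal$ has good reduction at the prime $pO_F$, and the reduction of $j(\Ecal)$ generates the residue field $\FF_{p^g}$. Supersingular $j$-invariants lie in $\FF_{p^2}$ and $g\geq3$, so the reduction is ordinary. Let $\beta,\bar\beta$ be its Frobenius eigenvalues. Then $v(\beta/\bar\beta)=\pm g$, and both signs occur as $v$ varies.

The cocharacters in $\Lambda$ which factor through the derived group are the multiples of $\lambda\colon t\mapsto\diag(t,1,t^{-1})$. We have $\langle\rho,\lambda\rangle=2g$, and $W_0$ acts by $\lambda\mapsto\pm\lambda$. The Satake parameters of $\Pi$ at $p$ are $1$ and $(\beta/\bar\beta)^{\pm2}$, so $\theta(\lambda)=(\beta/\bar\beta)^{\pm2}$. For either sign there is a valuation with $v(\theta(\lambda))=2g$.

(2) Here the derived group of $G$ is the restriction of scalars of $\mathrm{SL}_3$ from the unramified extension of $\QQ_p$ of degree $g$. Its cocharacters in $\Lambda$ are the triples $a\in\ZZ^3$ with sum zero, and $\langle\rho,a\rangle=g(a_1-a_3)$. Let $\qfr_1,\qfr_2,\qfr_3$ be the primes of $L$ above one of the two primes of $F_0$ over $p$. Each $\qfr_j$ is inert in $LF$. So, up to inversion, a Satake parameter is given by $a\mapsto\prod_jt_j^{a_j}$ with $t_j=\psi(\qfr_j)^g$. We have to show that every permutation of $(g,0,-g)$ is of the form $(v(t_1),v(t_2),v(t_3))$.

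Choose $h>0$ such that each $\qfr_j^h$ has a generator $x_j$ congruent to $1$ modulo the conductor of $\psi$. Then
\[
 \psi(\qfr_j)^h=\prod_{k=1}^3\big(\iota_k(x_j)/\overline{\iota_k(x_j)}\big)^{-n_k}.
\]
Let $v$ be a valuation which induces the chosen prime of $F_0$. Then $v\circ\iota_k$ induces $\qfr_{\gamma(k)}$ for a permutation $\gamma$, whereas the conjugate embeddings induce none of the $\qfr_j$. Hence $v(t_{\gamma(k)})=-gn_k$, and we obtain one permutation of $(g,0,-g)$. Composing $v$ with elements of $\Gal(\Qbar/F_0)$ yields its three cyclic shifts. Composing with complex conjugation changes all signs, because $\psi$ is unitary, and this yields the other three permutations.

The last assertion follows from Lemma~\ref{lem conditions} and Theorem~\ref{thm main}.
\end{proof}

\begin{rmk}
The set of primes in (1) has positive density if $F'$ is cyclic over $\QQ$, and the set in (2) has positive density if $F$ is cyclic over $\QQ$.

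To illustrate the shape of the filtration, consider case (1); what follows is not used above. The Langlands--Kottwitz recipe predicts that, up to roots of unity, the eigenvalues of $\Fr$ on the $\pi_f$-isotypic part are $q^m(\beta/\bar\beta)^{kf/g}$ for $|k|\leq m$. Their multiplicities should be proportional to the coefficient of $x^k$ in $(x+1+x^{-1})^m$. Such an eigenvalue has width $2f|k|$. By Corollary~\ref{cor ordinary}, its generalised eigenspace is supported on the Newton strata of codimension at least $m-|k|$, and not in any larger codimension. The Tate classes correspond to $k=0$, and the other values of $k$ give the remaining $m$ steps of the filtration.
\end{rmk}

\end{document}
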